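# The bosonic Brascamp–Lieb theorem: Gaussian optimizers for any number of inputs and outputs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Independent bosonic states are fed into several arbitrary Gaussian channels, which need not be jointly implementable. We prove that, for prescribed input entropies, the infimum of any positive combination of the output entropies can be taken over Gaussian states. Quadratic energy costs are allowed, and the resulting Brascamp–Lieb constants are additive. One consequence is the sharp entropic uncertainty principle for mixed states. Parts of the proof parallel the Fisher-information method of Ekrem and Ulukus, with noncommuting variables.

## 1. Problem and results

An $n$-mode system has quadratures $R=(q_1,p_1,\dots,q_n,p_n)$ with $[R_a,R_b]=i\Omega_{ab}$, and number operator $N$. All states have finite mean photon number, and $S$ is the von Neumann entropy. The one-mode thermal state $\tau_E$ with mean photon number $E$ has entropy
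$$g(E)=(E+1)\log(E+1)-E\log E.$$
A Gaussian channel acts on characteristic functions by $\chi(\xi)\mapsto\chi(X^T\xi)e^{-\xi^TY\xi/2}$. Output displacements do not affect entropies and are omitted.

A **datum** consists of:

- input systems $A_1,\dots,A_k$;
- Gaussian channels $\Phi_j:A_1\cdots A_k\to B_j$ and weights $c_j>0$, for $1\le j\le m$;
- Hamiltonians $H_i=R^Th_iR$ on $A_i$, with $h_i$ real and positive semidefinite.

For $d\in[0,\infty)^k$ and states $\rho=(\rho_1,\dots,\rho_k)$, put
$$F_d(\rho)=\sum_j c_jS\big(\Phi_j(\rho_1\otimes\cdots\otimes\rho_k)\big)-\sum_i d_iS(\rho_i)+\sum_i\operatorname{tr}\rho_iH_i .$$
The problem is whether Gaussian states determine $\inf F_d$. Classically, this is Lieb's theorem on the Brascamp–Lieb inequality [2], in its entropic form [3] and its multi-input extension [4].

### Best previous results

*Several outputs.* Berta, Sutter and Walter [5] formulated quantum Brascamp–Lieb inequalities and proved a bosonic inequality for geometric data. De Palma and Trevisan [6] treated linear functions of the quadratures under a scaling condition. There the optimum is approached at infinite temperature and the constant is classical.

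*One output.* The Gaussian optimizer conjectures are surveyed in [7].

- Giovannetti, Holevo and García-Patrón [8] found the minimum output entropy of phase-insensitive channels.
- A 2026 OpenAI manuscript [9] gives the beam-splitter entropy photon-number inequality conjectured by Guha, Erkmen and Shapiro. Beigi and Mehrabi [10] independently proved some of its consequences.
- Gao and Adesso [11, Proposition 2] essentially settled $k=m=1$ for arbitrary Gaussian channels.
- Two recent preprints treat the sharp quantum Young inequality [12] and Rényi optimizers [13]. I have not checked their full scope, and I claim no priority for single-output special cases.

To my knowledge, the general problem with several outputs was open. The single-output theorems do not apply to it, because the $\Phi_j$ may give overlapping subsystems or measure noncommuting observables.

### New results

The product of two data with the same $k,m,c_j$ has inputs $A_iA_i'$, channels $\Phi_j\otimes\Phi_j'$ and Hamiltonians $H_i+H_i'$.

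**Theorem 1.** For every datum:

**(a)** For each $s\in[0,\infty)^k$, the infimum of $F_0(\rho)$ subject to $S(\rho_i)=s_i$ for all $i$ is unchanged if the $\rho_i$ are required to be Gaussian. Consequently $\inf F_d$ equals its Gaussian infimum for every $d$.

**(b)** The quantity $\inf F_d\in[-\infty,\infty)$ is additive under products of data.

**Corollary 2 (uncertainty principle for mixed states).** Let $L_j\subset\mathbb R^{2n}$ be subspaces on which $\Omega$ vanishes, whose orthogonal projections satisfy $\sum_jc_jP_j=1$. Let $X_j$ be the outcome of measuring the quadratures along an orthonormal basis of $L_j$ in the state $\rho$. Then the differential entropies satisfy
$$\sum_jc_j\,h(X_j)\ \ge\ n\log\Big[\pi e\Big(1+2g^{-1}\big(S(\rho)/n\big)\Big)\Big],$$
with equality for every $\tau_E^{\otimes n}$.

In particular, the right side is the exact minimum of $h(q)+h(p)$ at each value of $S(\rho)$. For every mixed state it strictly improves both the Beckner–Białynicki-Birula–Mycielski bound $n\log\pi e$ [14] and the Frank–Lieb bound $S(\rho)+n\log2\pi$ [15].

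For one mode and $m\ge3$ quadratures forming a regular polygon, it gives $\sum_jh(X_j)\ge\frac m2\log\pi e$. This is the regular-polygon relation conjectured by Kechrimparis and Weigert [16].

**Corollary 3 (photon-number inequality for networks).** Suppose each $A_i$ is one mode. Suppose that, for one fixed choice of signs, each $\Phi_j$ intertwines the rotations $\exp(i\theta\sum_i\pm N_i)$ with passive Gaussian unitaries. For $n$-mode states $\rho_i$, put $E_i=g^{-1}(S(\rho_i)/n)$. Then
$$\sum_jc_jS\big(\Phi_j^{\otimes n}(\otimes_i\rho_i)\big)\ \ge\ n\sum_jc_jS\big(\Phi_j(\otimes_i\tau_{E_i})\big).$$

With $m=1$ this includes the entropy photon-number inequalities for the beam splitter and the amplifier. It also includes a photon-number version of the Zamir–Feder inequality [17], for any set of output ports of an interferometer.

### Method

Ekrem and Ulukus [1] met a combination of entropies that the entropy power inequality could not control. They converted entropies into Fisher information matrices by de Bruijn's identity. They then used the matrix Fisher information inequality for added Gaussian noise, together with the Cramér–Rao bound.

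These three steps have analogues here. Lemma 6 resembles the de Bruijn step. Lemma 8 is a Fisher information inequality in dual form, with the contribution of the noise retained. In Section 6 that contribution forces the score to be linear, which is the equality case of Cramér–Rao. The obstacle created by noncommutativity is removed in Lemma 10.

Rotating two copies of an optimizer goes back to Lieb [2]; see also Geng and Nair [18]. Second variations at a regularized minimizer are also used in [11]. Lemma 10 is in the spirit of the local additivity theorem of Gour and Friedland [19].

## 2. Reduction to regular data

We use the Gibbs variational principle, data processing for relative entropy, and the Kadison–Schwarz and operator Jensen inequalities. We also use four standard facts.

* **(F1)** Sets of states with bounded mean photon number are compact in trace norm, and $S$ is continuous on them. Also $S(\rho)\le ng(\operatorname{tr}\rho N/n)\le\operatorname{tr}\rho R^TR$ [20].
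* **(F2)** Mixing $\sigma$ with an independent state at transmissivity $\eta$ gives entropy at least $\eta S(\sigma)$ [21]. We need this only for Gaussian states.
* **(F3)** Call $f$ *Stieltjes* if $f(w)=\int_{[0,1]}(tw+1-t)^{-1}d\mu(t)$ for a finite nonzero positive measure $\mu$. If $f$ is Stieltjes, so is $1/(wf(w))$ [22, Theorems 6.2 and 7.3].
* **(F4)** If $\sigma$ is a mixture of $r$-mode coherent states with random mean $W\in\mathbb R^{2r}$, then $h(W)\le S(\sigma)+r\log2\pi\le h(W+Z)$, where $Z$ is an independent standard Gaussian. These are the Berezin–Lieb inequalities [23].

Let $\mathcal N_\eta$ mix each mode, at transmissivity $0<\eta<1$, with a bath mode in the state $\tau_1$. Write $\tau$ for the state of the whole bath. Call a datum **regular** if every $h_i$ is positive definite and every $\Phi_j$ has the form $\mathcal N_\eta\circ\Phi_j^0$ with $\Phi_j^0$ Gaussian.

**Proposition 4.** For a regular datum and $d\in(0,\infty)^k$, the functional $F_d$ has a unique minimizer, which is centered Gaussian. For a product of regular data with the same $\eta$, the minimizer is the product of the two minimizers.

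Sections 3–6 prove this proposition. We first deduce the results from it.

**Proof of Theorem 1.** For $0<\epsilon<1$, define $F^\epsilon_d$ using the regular datum $\mathcal N_{1-\epsilon}\circ\Phi_j$, $H_i+\epsilon R^TR$. By (F1), $F_0^\epsilon(\rho)\to F_0(\rho)$ for each fixed $\rho$. By (F1) and (F2), Gaussian inputs $\gamma$ satisfy
$$F_0^\epsilon(\gamma)\ge(1-\epsilon)F_0(\gamma)+\epsilon\sum_iS(\gamma_i).\tag{1}$$

(a) Fix $\rho$ with entropies $s_i$. Let $\gamma(d)$ be the minimizer of $F_d^\epsilon$, and let $v(d)$ be the minimum. By compactness and uniqueness, the entropies $S(\gamma_i(d))$ are continuous in $d$. Their negatives form a supergradient of the concave function $v$. Hence $v$ is differentiable, with $\partial_iv=-S(\gamma_i(d))$.

Testing with fixed states of entropies $s_i+1$ shows that $v(d)+d\cdot s\to-\infty$ as $|d|\to\infty$. So this function has a maximizer $d$ on $[\epsilon,\infty)^k$. There $S(\gamma_i)\ge s_i$, with equality unless $d_i=\epsilon$. Thus $F_d^\epsilon(\gamma)\le F_d^\epsilon(\rho)$ and (1) give
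$$(1-\epsilon)F_0(\gamma)\le F_0^\epsilon(\rho).$$

Lower the symplectic eigenvalues of $\gamma_i$ until its entropy is $s_i$. The old state is a mixture of displacements of the new one, so neither the energy nor any output entropy increases. Now let $\epsilon\to0$.

(b) Product inputs give one inequality. For the other, put $\tilde d_i=(1-\epsilon)d_i+\epsilon$. By Proposition 4 and (1), every input $\rho$ of the product datum satisfies
$$F^\epsilon_{\tilde d}(\rho)\ge(1-\epsilon)\big(\inf F_d+\inf F_d'\big),$$
where the infima refer to the two factors. Let $\epsilon\to0$. ∎

**Proof of Corollary 3.** Apply the proof of (a) to the $n$-fold product datum with $H_i=0$. Regularization preserves the rotation symmetry. By Proposition 4, each $\gamma_i$ is the $n$-th tensor power of a rotation-invariant one-mode Gaussian state, which is thermal. Lowering its symplectic eigenvalues equally gives $\tau_{E_i}^{\otimes n}$. ∎

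**Proof of Corollary 2.** First let $\rho$ be Gaussian, with covariance $V$ and symplectic eigenvalues $\nu_l\ge\frac12$. Concavity of the logarithm gives
$$\sum_jc_jh(X_j)\ge\tfrac12\sum_jc_j\operatorname{tr}P_j\log(2\pi eV)=\sum_{l=1}^n\log(2\pi e\nu_l).$$
The function $u\mapsto g(e^u-\frac12)$ is increasing and concave, and $S(\rho)=\sum_lg(\nu_l-\frac12)$. Jensen's inequality proves the Gaussian case.

In general, let $r_j=\dim L_j$. Let $\Phi_{j,\lambda}$ be the Gaussian channel that measures $X_j$ and prepares the coherent state with mean $(\lambda X_j,\lambda Y)$, where $Y$ is an independent standard Gaussian in $\mathbb R^{r_j}$. By (F4) there are constants $a_{j,\lambda}$, independent of the state, with
$$h(X_j)\le S(\Phi_{j,\lambda}\rho)-a_{j,\lambda}\le h(X_j+Z/\lambda)+\tfrac{r_j}2\log(1+\lambda^{-2}).$$
Apply Theorem 1(a), using the upper bound for $\rho$ and the lower bound for the Gaussian competitors. Let $\lambda\to\infty$. Differential entropy is upper semicontinuous under convergence in law with bounded second moments, and the claim follows. ∎

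## 3. Properties of a minimizer

Fix a regular datum and $d\in(0,\infty)^k$. Entropy grows at most logarithmically with energy, so sublevel sets of $F_d$ have bounded energy. By (F1) and lower semicontinuity of the energy, a minimizer exists.

Fix any minimizer $\rho$. It is centered, because displacements change no entropy. Put
$$\sigma_j=\Phi_j(\otimes_i\rho_i),\qquad K_j=-\log\sigma_j.$$
Let $\Phi_{ji}$ be the channel from $A_i$ to $B_j$ obtained by fixing the other inputs at their minimizing values. The letter $C$ denotes finite constants that may depend on the datum, $d$ and $\rho$.

For a faithful state $\varrho$, matrix entries always refer to an eigenbasis, with eigenvalues $\lambda_u=e^{-\kappa_u}$. For a unitary $W$,
$$D(W\varrho W^\dagger\|\varrho)=\sum_{u,v}|W_{uv}|^2\phi_{uv},\qquad \phi_{uv}=\lambda_v(\kappa_u-\kappa_v-1)+\lambda_u\ge0.\tag{2}$$
Note that $\phi_{uu}=0$.

**Lemma 5.** Each $\varrho\in\{\rho_i,\sigma_j\}$ is faithful, satisfies $-\log\varrho\le C(1+N)$ as forms, and has $\operatorname{tr}\varrho N^2<\infty$. For every state $\omega$ on $A_i$,
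$$d_i\operatorname{tr}(\omega-\rho_i)(-\log\rho_i)=\operatorname{tr}(\omega-\rho_i)H_i+\sum_jc_j\operatorname{tr}(\Phi_{ji}\omega-\sigma_j)K_j,\tag{3}$$
$$\sum_jc_jD(\Phi_{ji}\omega\|\sigma_j)\le d_iD(\omega\|\rho_i).\tag{4}$$

*Proof.* **Outputs.** Let $\chi_0$ be the characteristic function of $\Phi_j^0(\otimes_i\rho_i)$, and define
$$\chi_{\Theta\omega}(\xi)=\chi_\omega\big(\xi/\sqrt{1-\eta}\big)\,\chi_0\big(-\sqrt{\eta/(1-\eta)}\,\xi\big).$$
The map $\Theta$ is a channel. It is an amplifier whose idler is the reflected transpose of $\Phi_j^0(\otimes_i\rho_i)$. If $B_j$ has $n$ modes, Parseval's formula gives $\Theta^\dagger(\tau)=(1-\eta)^n\sigma_j$.

By operator Jensen, for $t>0$,
$$-\log(\sigma_j+t)\le-\log\Theta^\dagger(\tau+t)\le\Theta^\dagger\big(-\log(\tau+t)\big).$$
Let $t\downarrow0$. Since $-\log\tau$ is affine in $N$, we obtain $\operatorname{tr}\omega K_j\le C(1+\operatorname{tr}\omega N)$. In particular, $\sigma_j$ is faithful.

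**Inputs.** The form $\tilde H_i=H_i+\sum_jc_j\Phi_{ji}^\dagger(K_j)$ lies between two positive multiples of $1+N$. It is therefore closed and defines a self-adjoint operator.

We have $S(\Phi_{ji}\omega)\le\operatorname{tr}(\Phi_{ji}\omega)K_j$, with equality at $\omega=\rho_i$. Hence $\rho_i$ minimizes $\operatorname{tr}\omega\tilde H_i-d_iS(\omega)$, and so
$$\rho_i\propto e^{-\tilde H_i/d_i}.$$
This proves faithfulness and (3). It also shows that $1-\log\rho_i$ and $1+N$ are comparable forms. By (3), the right side of (4) minus the left side is the change in $F_d$ when $\rho_i$ is replaced by $\omega$. This proves (4).

**Moments.** Take $\omega=e^{izR_a}\rho_ie^{-izR_a}$ in (3). Each output is displaced by $O(z)$, and the same displacement can be produced by displacing the bath. Data processing gives $D(\Phi_{ji}\omega\|\sigma_j)\le Cz^2$. No entropy changes and $\rho_i$ is centered, so (3) gives $D(\omega\|\rho_i)\le Cz^2$.

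By (2) and Fatou's lemma, $\sum|(R_a)_{uv}|^2\phi_{uv}<\infty$. Comparability of the forms gives $\sum_u|(R_a)_{uv}|^2\le C(1+\kappa_v)$. By min–max it also gives $\sum_v\lambda_v(1+\kappa_v)^2<\infty$. Therefore
$$\sum_{u,v}|(R_a)_{uv}|^2\lambda_v\kappa_u<\infty.\tag{5}$$
So $N^{1/2}R_a\rho_i^{1/2}$ is Hilbert–Schmidt for every $a$, which implies $\operatorname{tr}\rho_iN^2<\infty$. Gaussian channels preserve finiteness of fourth moments, so $\operatorname{tr}\sigma_jN^2<\infty$ as well. ∎

The conclusions of the lemma imply that (5) also holds for each $\sigma_j$.

### Rotating two copies

Call all modes *active*. Alternatively, if the datum is a product, call only the modes of its first factor active. Everything below holds for either choice.

On two copies of an input or output system, put
$$\Gamma=\sum_{a,b\text{ active}}\Omega_{ab}R_a\otimes R_b,\qquad U_\theta=e^{i\theta\Gamma}.$$
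This beam splitter rotates the two copies of each active quadrature by the angle $\theta$. It preserves the total photon number and $H_i\otimes1+1\otimes H_i$. The formula for characteristic functions shows that $\Phi_j^{\otimes2}$ intertwines the simultaneous rotation of all inputs with the rotation of the output.

Write $\bar\varrho=\varrho\otimes\varrho$, $\mathbf u=(u,u')$ and $\lambda_{\mathbf u}=\lambda_u\lambda_{u'}$. The Fisher information of the rotation is
$$I(\varrho)=\sum_{\mathbf u,\mathbf v}|\Gamma_{\mathbf{uv}}|^2(\lambda_{\mathbf u}-\lambda_{\mathbf v})(\log\lambda_{\mathbf u}-\log\lambda_{\mathbf v}).$$

**Lemma 6.** We have
$$\sum_id_iI(\rho_i)=\sum_jc_jI(\sigma_j)=:I<\infty.$$
Both partial traces of $[\Gamma,\bar\rho_i]$ vanish, and
$$[\Gamma,\bar\sigma_j]=\sum_i\Phi_{ji}^{\otimes2}\big([\Gamma,\bar\rho_i]\big).\tag{6}$$

*Proof.* Let $\varrho\in\{\rho_i,\sigma_j\}$ and $\hat N=1+N\otimes1+1\otimes N$. Since $\Gamma$ is linear in each copy, Lemma 5 shows that $\hat N^{1/2}\Gamma\bar\varrho^{1/2}$ is Hilbert–Schmidt. As $U_\theta$ commutes with $\hat N$, the map $\theta\mapsto\hat N^{1/2}U_\theta\bar\varrho^{1/2}$ is differentiable in Hilbert–Schmidt norm.

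Differentiating the intertwining relation gives (6). The partial traces vanish because $\rho_i$ is centered.

Since $\phi_{\mathbf{uv}}\le\lambda_{\mathbf v}\kappa_{\mathbf u}+\lambda_{\mathbf u}$,
$$\sum|B_{\mathbf{uv}}|^2\phi_{\mathbf{uv}}\le C\|\hat N^{1/2}B\bar\varrho^{1/2}\|_{\rm HS}^2+\|B^\dagger\bar\varrho^{1/2}\|_{\rm HS}^2.$$
Apply this to $B=\Gamma$ and to $B=(U_\theta-1)/\theta-i\Gamma$. With (2), it shows that $I(\varrho)<\infty$ and
$$\operatorname{tr}(\omega+\omega'-2\varrho)(-\log\varrho)=D(U_\theta\bar\varrho U_\theta^\dagger\|\bar\varrho)=\tfrac12\theta^2I(\varrho)+o(\theta^2),\tag{7}$$
where $\omega,\omega'$ are the marginals of $U_\theta\bar\varrho U_\theta^\dagger$.

The input marginals $\omega_i,\omega_i'$ have zero derivative at $\theta=0$. Hence they differ from $\rho_i$ by $o(\theta)$ in the norm $\|(1+N)^{1/2}\,\cdot\,(1+N)^{1/2}\|_1$. By Lemma 5, the multilinear map $(X_i)\mapsto\operatorname{tr}\Phi_j(\otimes_iX_i)K_j$ is bounded in these norms. Thus
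$$\operatorname{tr}\big(\Phi_j(\otimes_i\omega_i)-\sigma_j\big)K_j=\sum_i\operatorname{tr}(\Phi_{ji}\omega_i-\sigma_j)K_j+o(\theta^2),$$
and likewise for the $\omega_i'$. The states $\Phi_j(\otimes_i\omega_i)$ and $\Phi_j(\otimes_i\omega_i')$ are the marginals of the rotated output.

Sum (3) over $i$ and over both marginals. The energy terms cancel, and (7) gives the claimed equality. ∎

## 4. Two one-copy inequalities

Let $\Lambda(a,b)=(a-b)/(\log a-\log b)$, with $\Lambda(a,a)=a$, and write $\Lambda_{uv}=\Lambda(\lambda_u,\lambda_v)$. On each input or output system, use its state $\rho_i$ or $\sigma_j$ to define
$$\|Z\|^2=\sum\Lambda_{uv}|Z_{uv}|^2,\qquad \|Z\|_+^2=\sum\lambda_u|Z_{uv}|^2,\qquad \|Z\|_-^2=\sum\lambda_v|Z_{uv}|^2.$$
All three are finite for bounded $Z$. A matrix is *finite* if it has finitely many nonzero entries. For bounded $Z$ on $B_j$, put
$$T_{ij}Z=\Phi_{ji}^\dagger(Z)-\operatorname{tr}(\sigma_jZ)\,1,\qquad \ell_a(Z)=\operatorname{tr}\big([R_a,\sigma_j]Z\big).$$

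The first inequality concerns one input and all outputs.

**Lemma 7.** For each $i$ and finite matrices $Z_j$,
$$\Big\|\sum_jc_jT_{ij}Z_j\Big\|^2\le d_i\sum_jc_j\|Z_j\|^2.$$

*Proof.* Both sides split over Hermitian and anti-Hermitian parts, so assume each $Z_j$ is Hermitian. Put $Y=\sum_jc_jT_{ij}Z_j$, and note that $\operatorname{tr}\rho_iY=0$.

In (4) take $\omega=\rho_i+t\delta$, with $\delta$ finite, Hermitian and traceless. Use the variational bound
$$D(\Phi_{ji}\omega\|\sigma_j)\ge t\operatorname{tr}(\Phi_{ji}\omega)Z_j-\log\operatorname{tr}e^{\log\sigma_j+tZ_j}.$$
The nonlinear terms now involve perturbations of finite blocks only. Their expansion to order $t^2$ gives
$$2\operatorname{tr}\delta Y-d_i\sum|\delta_{uv}|^2/\Lambda_{uv}\le\sum_jc_j\|Z_j\|^2.$$
Choose $\delta_{uv}=\Lambda_{uv}(Y-y_M1)_{uv}/d_i$ for $u,v\le M$ and zero otherwise, where $y_M$ makes $\delta$ traceless. As $M\to\infty$ we have $y_M\to0$, and the left side tends to $\|Y\|^2/d_i$. ∎

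The second inequality concerns one output and all inputs.

**Lemma 8.** There is $c_0>0$ such that, for each $j$, each bounded $Z$ on $B_j$ and either sign,
$$\sum_i\|T_{ij}Z\|_\pm^2+c_0\sum_a|\ell_a(Z)|^2\le\|Z\|_\pm^2.$$

*Proof.* Pull $Z$ back to an operator $\tilde Z$ on the inputs and the bath, whose joint state is $\rho_1\otimes\cdots\otimes\rho_k\otimes\tau$. Kadison–Schwarz gives $\|\tilde Z\|_\pm\le\|Z\|_\pm$.

Mean-zero operators on different factors of a product state are orthogonal for both inner products. The projections of $\tilde Z$ onto these subspaces are the $T_{ij}Z$ and an operator $Y$ on the bath. Bessel's inequality gives
$$\sum_i\|T_{ij}Z\|_\pm^2+\|Y\|_\pm^2\le\|Z\|_\pm^2.$$

Displacing the bath displaces the output, so $\operatorname{tr}([R_a,\tau]Y)=\sqrt{1-\eta}\,\ell_a(Z)$. Since $\tau$ is thermal, $[R_a,\tau]=\tau L=L'\tau$ for complex linear combinations $L,L'$ of quadratures. Cauchy–Schwarz now gives $|\ell_a(Z)|\le C\|Y\|_\pm$. ∎

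## 5. Passing to two copies

The logarithmic mean is not multiplicative, so the norm $\|\cdot\|$ for $\bar\varrho$ is not the tensor square of the norm for $\varrho$. This section deals with that difficulty.

To a two-copy entry $(\mathbf u,\mathbf v)$ assign
$$\alpha_1=\tfrac12\log(\lambda_u/\lambda_v),\qquad \alpha_2=\tfrac12\log(\lambda_{u'}/\lambda_{v'}).$$
Define
$$b=\alpha\coth\alpha,\qquad x=b+\alpha,\qquad y=b-\alpha,\qquad w=xy=\frac{\alpha^2}{\sinh^2\alpha}.$$
Subscripts $1,2$ indicate evaluation at $\alpha_1,\alpha_2$. Removable singularities are filled in by continuity. Then $\lambda_u=x_1\Lambda_{uv}$ and $\lambda_v=y_1\Lambda_{uv}$, and
$$\Lambda(\lambda_{\mathbf u},\lambda_{\mathbf v})=G\,\Lambda_{uv}\Lambda_{u'v'},\qquad G=\frac{b_1\alpha_2+b_2\alpha_1}{\alpha_1+\alpha_2}.\tag{8}$$

Both $b$ and $w$ are even in $\alpha$, and $b$ is a decreasing function of $w\in(0,1]$.

**Lemma 9.** The function $f=-db/dw$ is the restriction to $(0,1]$ of a Stieltjes function.

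*Proof.* We have $db/d\alpha=(b-w)/\alpha$ and $dw/d\alpha=2w(1-b)/\alpha$. Hence
$$f(w)=\frac1{2w}\Big(1+\frac{1-w}{b-1}\Big).$$
Since $b=1$ at $w=1$, this says that $f$ is a fixed point of the map
$$(\mathcal F\psi)(w)=\frac1{2w}\Big(1+\frac1{\bar\psi(w)}\Big),\qquad \bar\psi(w)=\int_0^1\psi(sw+1-s)\,ds.$$

The map $\psi\mapsto\bar\psi$ preserves Stieltjes functions, directly from their definition. By (F3), so does $\mathcal F$.

Iterate $\mathcal F$ from $\psi_0=1/(2w)$. On $(0,1]$, the function $f$ and all iterates are at least $\frac12$, and $1\le f/\psi_0\le3$. The function $u\mapsto\log(1+e^{-u})$ is $\frac23$-Lipschitz where $e^u\ge\frac12$. Therefore
$$\sup_{(0,1]}|\log(\psi_l/f)|\le(2/3)^l\log3.$$
The representing measures of the $\psi_l$ have bounded masses $\psi_l(1)$. A weak limit point of them represents $f$. ∎

For a positive function $r(\alpha_1,\alpha_2)$ and a two-copy matrix $B$, put
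$$\|B\|_r^2=\sum r\,\Lambda_{uv}\Lambda_{u'v'}|B_{\mathbf{uv}}|^2.$$
For a family $Z=(Z_j)$ of finite two-copy output matrices, define
$$(\mathcal TZ)_i=\sum_jc_j(T_{ij}\otimes T_{ij})Z_j,$$
$$\mathrm{In}_r(Z)=\sum_id_i^{-1}\|(\mathcal TZ)_i\|_r^2,\qquad \mathrm{Out}_r(Z)=\sum_jc_j\|Z_j\|_r^2,$$
$$\Delta(Z)=c_0\sum_{j,a}c_j\|(\ell_a\otimes\mathrm{id})Z_j\|^2.$$

**Lemma 10.** $\ \mathrm{In}_G(Z)\le\mathrm{Out}_G(Z)-\frac12\Delta(Z)$.

*Proof.* Call $r$ *admissible* if $\mathrm{In}_r\le\mathrm{Out}_r$ on all finite families.

**Step 1: four admissible weights.** The norm $\|\cdot\|_{x_1}$ is the Hilbert tensor product of $\|\cdot\|_+$ and $\|\cdot\|$. Apply Lemma 7 in the second factor, for each fixed entry of the first. This gives
$$\mathrm{In}_{x_1}(Z)\le\sum_jc_j\sum_i\|(T_{ij}\otimes\mathrm{id})Z_j\|^2_{x_1},$$
where the norms on the right are taken on $A_iB_j$. Now apply Lemma 8 in the first factor, for each fixed entry of the second. The same argument works for $y_1$, so
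$$\mathrm{In}_r(Z)\le\mathrm{Out}_r(Z)-\Delta(Z)\qquad(r=x_1,y_1).\tag{9}$$
Exchanging the factors shows that $x_2$ and $y_2$ are admissible.

**Step 2: closure properties.** Positive sums and integrals of admissible weights are admissible. So is
$$r=\Big(\int r_t^{-1}d\mu(t)\Big)^{-1},$$
provided the $r_t$ are admissible and $0<r<\infty$. To see this, put $Z_t=(r/r_t)Z$ entrywise, so that $Z=\int Z_t\,d\mu$. Cauchy–Schwarz on each input entry gives
$$\mathrm{In}_r(Z)\le\int\mathrm{In}_{r_t}(Z_t)\,d\mu\le\int\mathrm{Out}_{r_t}(Z_t)\,d\mu=\mathrm{Out}_r(Z).$$

**Step 3: a fifth weight.** Since $\Lambda(x,y)=1$,
$$1=\Big(\int_0^1\frac{ds}{sx+(1-s)y}\Big)^{-1},\qquad w=\int_0^1\Big(\frac sx+\frac{1-s}y\Big)^{-1}ds.$$
Thus $1$, $w_1$ and $w_2$ are admissible. Put $Q=-(w_1-w_2)/(b_1-b_2)>0$. By Lemma 9,
$$\frac1Q=\int_0^1f\big(sw_1+(1-s)w_2\big)\,ds=\iint\frac{d\mu(t)\,ds}{t(sw_1+(1-s)w_2)+1-t}.$$
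So $Q$ is admissible.

**Step 4: assembling $G$.** We claim that, for every $z\in\mathbb C$,
$$G|z|^2=\min_{z_++z_-=z}\Big[(x_1+y_2)|z_+|^2+(y_1+x_2)|z_-|^2+\tfrac Q2|z_+-z_-|^2\Big].\tag{10}$$
It suffices to take $z=1$ and $z_\pm=(1\pm t)/2$ with $t$ real. Twice the bracket is then
$$b_1+b_2+2(\alpha_1-\alpha_2)t+(b_1+b_2+Q)t^2.$$
From $w=b^2-\alpha^2$ we get $b_1+b_2+Q=(\alpha_1^2-\alpha_2^2)/(b_1-b_2)$. Hence the minimum over $t$ is
$$b_1+b_2-\frac{(\alpha_1-\alpha_2)(b_1-b_2)}{\alpha_1+\alpha_2}=2G.$$
The cases $\alpha_1=\pm\alpha_2$ follow by continuity. This proves (10).

Split $Z=Z_++Z_-$ optimally in (10) at every output entry. Applying (10) at the input entries gives
$$\mathrm{In}_G(Z)\le\mathrm{In}_{x_1+y_2}(Z_+)+\mathrm{In}_{y_1+x_2}(Z_-)+\tfrac12\mathrm{In}_Q(Z_+-Z_-).$$
By (9) and admissibility, the right side is at most $\mathrm{Out}_G(Z)-\Delta(Z_+)-\Delta(Z_-)$. Finally, $\Delta$ is a nonnegative quadratic form, so $\Delta(Z_+)+\Delta(Z_-)\ge\frac12\Delta(Z)$. ∎

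## 6. Proof of Proposition 4

**The remainder vanishes.** On an output with state $\sigma=\sigma_j$, define the score matrices entrywise by
$$(\zeta_a)_{uv}=(R_a)_{uv}(\log\lambda_v-\log\lambda_u),\qquad \Xi_{\mathbf{uv}}=\Gamma_{\mathbf{uv}}(\log\lambda_{\mathbf v}-\log\lambda_{\mathbf u}).$$
From now on quadrature indices range over the active modes. Then
$$\Xi=\sum_{b,c}\Omega_{bc}\,(\zeta_b\otimes R_c+R_b\otimes\zeta_c),\tag{11}$$
and $[\Gamma,\bar\sigma]_{\mathbf{uv}}=\Lambda(\lambda_{\mathbf u},\lambda_{\mathbf v})\,\Xi_{\mathbf{uv}}$.

Let $Z^M$ be the family of matrices $\Xi$, one for each output, truncated to indices at most $M$. By (8), $I_M:=\mathrm{Out}_G(Z^M)$ increases to $I$. By (6) and the vanishing partial traces,
$$I_M=\sum_jc_j\operatorname{tr}\big([\Gamma,\bar\sigma_j]^\dagger Z_j^M\big)=\sum_i\operatorname{tr}\big([\Gamma,\bar\rho_i]^\dagger(\mathcal TZ^M)_i\big).$$
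Cauchy–Schwarz, Lemma 6 and Lemma 10 give
$$I_M^2\le\Big(\sum_id_iI(\rho_i)\Big)\,\mathrm{In}_G(Z^M)\le I\,\big(I_M-\tfrac12\Delta(Z^M)\big).$$
If $I>0$, it follows that $\Delta(Z^M)\to0$. If $I=0$, then $Z^M=0$ and the same conclusion holds.

**The score is linear.** The Fisher information matrix of $\sigma$ is
$$J_{ab}=\sum_{u,v}(R_a)_{vu}(R_b)_{uv}(\lambda_u-\lambda_v)(\log\lambda_u-\log\lambda_v).$$
The sum converges absolutely by (5), and exchanging $u$ and $v$ shows that $J$ is symmetric.

On truncations of $\zeta_b$ the functional $\ell_a$ converges to $-J_{ab}$. On truncations of $R_b$ it converges to $\operatorname{tr}\sigma[R_b,R_a]=i\Omega_{ba}$. By (11), $(\ell_a\otimes\mathrm{id})Z_j^M$ therefore converges entrywise to $i\zeta_a-(J\Omega R)_a$. Since $\Delta(Z^M)\to0$,
$$\zeta=-iJ\Omega R.$$

Substitute this into (11). The coefficient matrix of the operators $R_b\otimes R_c$ is
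$$-i(\Omega^TJ\Omega+\Omega J\Omega)=0.$$
Hence $\Xi=0$ on every output, and $I=0$. By Lemma 6, $I(\rho_i)=0$ for every $i$. So $[\Gamma,\bar\rho_i]=0$, and
$$U_\theta(\rho_i\otimes\rho_i)U_\theta^\dagger=\rho_i\otimes\rho_i\qquad\text{for all }\theta.\tag{12}$$

**Gaussianity.** Take all modes active and $\theta=\pi/4$. By (12), the characteristic function of $\rho_i$ satisfies $\chi(\xi)=\chi(\xi/\sqrt2)^2$. Iterating gives $\chi(\xi)=\chi(2^{-l/2}\xi)^{2^l}$. Since $\rho_i$ is centered with finite covariance $V_i$, the right side tends to $e^{-\xi^TV_i\xi/2}$. Thus every minimizer is centered Gaussian.

**Products.** For a product datum, take only the first factor active and $\theta=\pi$. By (12), $\rho_i$ is invariant under changing the sign of the active quadratures. Its covariance is therefore block diagonal. Being Gaussian, $\rho_i$ is a product across the two data. The functional is additive on such products, so the minimizers of the product datum are exactly the products of minimizers.

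**Uniqueness.** Let $\gamma,\gamma'$ be two minimizers of one datum. Then $(\gamma_i\otimes\gamma_i')_i$ minimizes the product of the datum with itself. The functional of this product is invariant under the rotation between the two copies, so the rotation of this minimizer by $\pi/4$ is also a minimizer.

By the previous paragraph, the rotated states are products. Their cross-covariances are $\pm(V_i-V_i')/2$, so $V_i=V_i'$ for all $i$. Hence $\gamma=\gamma'$. ∎

## References

1. E. Ekrem, S. Ulukus, *The secrecy capacity region of the Gaussian MIMO multi-receiver wiretap channel*, arXiv preprint (March 2009); IEEE Trans. Inf. Theory 57 (2011).
2. E. H. Lieb, *Gaussian kernels have only Gaussian maximizers*, Invent. Math. 102 (1990).
3. E. Carlen, D. Cordero-Erausquin, *Subadditivity of the entropy and its relation to Brascamp–Lieb type inequalities*, Geom. Funct. Anal. 19 (2009).
4. V. Anantharam, V. Jog, C. Nair, *Unifying the Brascamp–Lieb inequality and the entropy power inequality*, IEEE Trans. Inf. Theory 68 (2022).
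5. M. Berta, D. Sutter, M. Walter, *Quantum Brascamp–Lieb dualities*, Commun. Math. Phys. 401 (2023).
6. G. De Palma, D. Trevisan, *The generalized strong subadditivity of the von Neumann entropy for bosonic quantum systems*, J. Math. Phys. 65 (2024).
7. G. De Palma, D. Trevisan, V. Giovannetti, L. Ambrosio, *Gaussian optimizers for entropic inequalities in quantum information*, J. Math. Phys. 59 (2018).
8. V. Giovannetti, A. S. Holevo, R. García-Patrón, *A solution of Gaussian optimizer conjecture for quantum channels*, Commun. Math. Phys. 334 (2015).
9. OpenAI, manuscript on the entropy photon-number inequality (2026), as reported in [10].
10. S. Beigi, H. Mehrabi, *From qubit tensorization to Gaussian optimizers in bosonic systems*, arXiv:2610.28902.
11. Y. Gao, G. Adesso, *Entanglement cost and classical capacity of multimode Gaussian states and channels*, arXiv:2611.22915.
12. *Quantum sharp Young inequality*, arXiv:2612.16469.
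13. *Gaussian is all you need: Rényi optimizers and optical channel simulation*, arXiv:2611.33955.
14. W. Beckner, Ann. of Math. 102 (1975); I. Białynicki-Birula, J. Mycielski, Commun. Math. Phys. 44 (1975).
15. R. L. Frank, E. H. Lieb, *Entropy and the uncertainty principle*, Ann. Henri Poincaré 13 (2012).
16. S. Kechrimparis, S. Weigert, *Geometry of uncertainty relations for linear combinations of position and momentum*, J. Phys. A 51 (2018).
17. R. Zamir, M. Feder, *A generalization of the entropy power inequality with applications*, IEEE Trans. Inf. Theory 39 (1993).
18. Y. Geng, C. Nair, *The capacity region of the two-receiver Gaussian vector broadcast channel with private and common messages*, IEEE Trans. Inf. Theory 60 (2014).
19. G. Gour, S. Friedland, *The minimum entropy output of a quantum channel is locally additive*, IEEE Trans. Inf. Theory 59 (2013).
20. A. S. Holevo, *Quantum Systems, Channels, Information*, De Gruyter, Chapters 11–12.
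21. R. König, G. Smith, *The entropy power inequality for quantum systems*, IEEE Trans. Inf. Theory 60 (2014).
22. R. Schilling, R. Song, Z. Vondraček, *Bernstein Functions*, 2nd ed., De Gruyter (2012).
23. A. Wehrl, *On the relation between classical and quantum-mechanical entropy*, Rep. Math. Phys. 16 (1979).
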